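\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\tr}{tr}

\title{Stability and Hardness for Independent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm finds a maximum independent set of an $N$-vertex graph whenever the instance is $N$-stable in the sense of Bilu and Linial. We show that no efficient algorithm does much better. For every $\eps>0$, there is no polynomial-time algorithm for $N^{1-\eps}$-stable instances, even unweighted ones, unless 3SAT has randomized algorithms running in time $2^{O(n^\delta)}$ for every $\delta>0$. Earlier lower bounds either stopped at $\sqrt N$ and assumed the planted clique conjecture, or applied only to algorithms that must also detect instability. The same threshold follows for Vertex Cover and Node Multiway Cut, although both have $2$-approximation algorithms.
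\end{abstract}

\section{Introduction}

Maximum Independent Set cannot be approximated within a factor $N^{1-\eps}$ unless $P=NP$~\cite{Has,Zuc07}. The graphs that witness this have many nearly optimal solutions, while in applications one often expects a single clear answer. Is the problem still hard when such an answer exists?

Bilu and Linial~\cite{BL} made this question precise by asking that the optimum survive errors in the weights.

\begin{definition}[$\gamma$-stability]
A vertex-weighted graph is \emph{$\gamma$-stable} if it has an independent set $S^*$ that is the unique optimum whenever each weight is multiplied by its own factor from $[1,\gamma]$.
\end{definition}

An algorithm for $\gamma$-stable instances must output $S^*$ on those instances and may do anything on others. The basic question is \textbf{how large $\gamma$ must be for an efficient algorithm to exist}. The smallest such $\gamma$ is the \emph{stability threshold} of the problem.

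Chatziafratis, Roughgarden and Vondr\'ak~\cite{CRV} showed that greedy solves $p$-stable instances of every $p$-extendible system. This covers $N$-stable graphs. Angelidakis, Awasthi, Blum, Chatziafratis and Dan~\cite{ABBCD} solved $\eps N$-stable graphs for every fixed $\eps>0$. They also ruled out $N^{1/2-\eps}$-stable graphs under the planted clique conjecture. This left open the range between $\sqrt N$ and $N$, as well as hardness at any polynomial level of stability under a worst-case assumption.

Hardness of approximation does not answer these questions. Angelidakis, Makarychev and Makarychev~\cite{AMM} used it to rule out \emph{robust} algorithms for $N^{1-\eps}$-stable instances. A robust algorithm must, on every input, either output an optimum or correctly report that the input is unstable. Their argument shows that stability is hard to certify. To rule out all algorithms, one must hide an unknown witness in an instance that really is stable.

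\subsection{Our Results}

We determine the stability threshold up to a factor $N^{\eps}$.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1)$. Suppose a randomized algorithm running in time $2^{(\log N)^{O(1)}}$ finds the maximum independent set of every unweighted $N^{1-\eps}$-stable graph with probability at least $2/3$. Then, for every $\delta>0$, 3SAT on formulas of size $n$ has a randomized algorithm running in time $2^{O(n^\delta)}$.
\end{theorem}

The conclusion contradicts the randomized Exponential Time Hypothesis by a wide margin. Our reduction takes subexponential time, so we do not obtain hardness from $NP\ne RP$ alone. Table~\ref{tab} compares the result with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\hline
Stability & Result & Assumption & Source\\ \hline
$N$ & greedy succeeds & none & \cite{CRV}\\
$\eps N$ & polynomial-time algorithm & none & \cite{ABBCD}\\
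$N^{1-\eps}$ & no \emph{robust} algorithm & $P\neq NP$ & \cite{AMM}\\
$N^{1/2-\eps}$ & no algorithm & planted clique & \cite{ABBCD}\\
$N^{1-\eps}$ & no algorithm & 3SAT needs time $2^{n^{\Omega(1)}}$ & Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\caption{Old and new results for stable instances of Independent Set.}\label{tab}
\end{table}

Section~\ref{sec:warm} starts from an exchange argument: boost only the elements that a rival solution adds, and compare them with the elements they evict from the optimum. In a similar argument of~\cite{CRV}, an upper bound on evictions gives recovery. We build graphs in which every wrong vertex evicts far more vertices than any rival can add. This calls for a proof system in which it is extremely unlikely that a test accepts while reading \emph{even one} wrong symbol.

Section~\ref{sec:encode} encodes a unique satisfying assignment as a low-degree polynomial map. Every other low-degree map fails a rank check with overwhelming probability, and the degree is only logarithmic in the size of the check.

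Section~\ref{sec:tests} builds the proof system. It places many queries on a low-degree surface, so that one wrong answer forces most answers to be wrong. The cost of doing so is polynomial in the degree, while the gain grows with the size of the rank check. This exponential gap yields the exponent $1-\eps$.

Appendix~\ref{app} transfers the result to other problems. In particular, when $p$ is part of the input, the threshold $p$ of greedy for $p$-extendible systems is optimal among efficient algorithms up to a factor $p^\eps$.

\subsection{Further Related Work}

Algorithms for stable instances are known for cut problems~\cite{BL,MMV,AMM} and clustering~\cite{ABS,AMM}. Lower bounds against all algorithms are rarer. Makarychev, Makarychev and Vijayaraghavan~\cite{MMV} gave one for Max $k$-Cut with $k\ge3$. The closest worst-case result to ours is by Friggstad, Khodamoradi and Salavatipour~\cite{FKS}. They used strong PCPs~\cite{DGG,Par} to prove hardness of $(1+\eps_0)$-stable $k$-means for a small constant $\eps_0$.

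Several of our tools are standard. The conflict graph is from~\cite{FGLSS}, and its random sparsification from~\cite{Zuc96}. Comparing many tables on a few shared symbols is the amortization idea of~\cite{Has,ST}, which Khot~\cite{Kho} carried out with Hadamard codes. We also use the sum-check protocol~\cite{LFKN} and aggregation of queries along curves~\cite{ALMSS}. Our rank gap is a unique-solution analogue of the superposition gap of Khot and Saket~\cite{KS}; see also~\cite{GRT}. What is new is the guarantee against a single wrong symbol, and a way to obtain it without giving up amortization.

\section{Preliminaries}\label{sec:prelim}

We collect the outside results that we use and then fix the parameters.

\begin{itemize}
\item \emph{Unique solutions}~\cite{VV}. There is a randomized polynomial-time map between 3CNF formulas with two properties. Every satisfying assignment of the output gives one of the input. If the input is satisfiable, then with inverse-polynomial probability the output has exactly one satisfying assignment. So it suffices to find the unique satisfying assignment $a^*\in\{0,1\}^n$ of a given 3CNF formula.

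\item \emph{Polynomials.} Degree means total degree. A nonzero polynomial of degree at most $d$ over $\F_Q$ vanishes at a uniform point with probability at most $d/Q$ (Schwartz--Zippel). A \emph{polynomial map} of degree at most $d$ is a tuple of such polynomials.

\item \emph{Low-degree test} (Arora and Sudan~\cite{AS}, in list-decoding form). There is an absolute integer $c_0\ge2$ with the following property. Let $Q\ge(2\ell d)^{c_0}$ and let $G:\F_Q^\ell\to\F_Q$ be any function. Then there are at most $Q^{1/4}$ polynomials $G_1,G_2,\dots$ of degree at most $d$ such that, for every assignment of polynomials of degree at most $d$ to the lines of $\F_Q^\ell$,
\[
\Pr[\text{the line's polynomial equals $G$ at $x$, but no $G_i$ does}]\le Q^{-1/c_0}.
\]
The probability is over a uniform line and a uniform point $x$ on it.

\item \emph{Constants.} Fix $\eps,\delta\in(0,1)$. For an integer $h\ge5$, put
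\[
J=3h+1,\quad r=\lceil 6J/\delta\rceil,\quad d=6r,\quad g=2^{h-2},\quad f=g^2/4,\quad s=c_0(f^2+f+1).
\]
Since $d$ is linear in $h$ and $g$ is exponential, we can fix $h$ so that
\begin{equation}\label{eq:gap}
96(d+1)^2/g\le\eps/4.
\end{equation}

\item \emph{Growing parameters.} Put $m=\lceil n^{\delta/3}\rceil$ and $D=Cm^2$, where the integer constant $C\ge1$ is chosen in Section~\ref{sec:finish}. Let $q$ be the least power of two with $q\ge4(d+1)D$, and let $Q=q^s$. All statements assume that $n$ is large in terms of the constants.
\end{itemize}

\section{Warm-up: Stability from Rigid Tests}\label{sec:warm}

We first restate stability as an exchange inequality, using a perturbation like those in the recovery proofs of~\cite{CRV}.

\begin{lemma}\label{lem:exchange}
An unweighted graph is $\gamma$-stable with optimum $S^*$ if and only if $|S^*\sm S|>\gamma|S\sm S^*|$ for every independent set $S\ne S^*$.
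\end{lemma}

\begin{proof}
In any perturbation, $S^*\sm S$ has weight at least $|S^*\sm S|$ and $S\sm S^*$ has weight at most $\gamma|S\sm S^*|$. Boosting exactly the vertices of $S\sm S^*$ by $\gamma$ attains both bounds.
\end{proof}

A \emph{test system} consists of a finite set of \emph{positions} and a distribution over \emph{tests}. A \emph{table} assigns an element of $\F_q$ to every position. A test consists of a set of positions, which it \emph{reads}, and a collection of assignments to those positions, called its \emph{views}.

\begin{definition}[Rigidity]
A test system is \emph{$(M,\Pi)$-rigid} at a table $H^*$ if:
\begin{enumerate}
\item There are at most $\Pi$ positions, and a random test reads each of them with probability at least $1/\Pi$.
\item Every test has at most $M^{\eps/4}$ views, and one of them agrees with $H^*$. We call that view \emph{true} and the others \emph{wrong}.
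\item For every table $H$, the probability that a random test has a wrong view agreeing with $H$ is at most $1/M$.
\end{enumerate}
\end{definition}

Sample $M$ tests independently. The \emph{conflict graph} has a vertex for each view of each sampled test. Two vertices are adjacent if their views assign different values to some position. The true views form an independent set $S^*$.

\begin{theorem}\label{thm:graph}
Let the test system be $(M,\Pi)$-rigid, with $q\le\Pi\le M^{\eps/8}$. With probability tending to $1$ as $\Pi\to\infty$, every position is read by a sampled test, and the conflict graph is $N^{1-\eps}$-stable with optimum $S^*$. Here $N\le M^{1+\eps/4}$ is its number of vertices.
\end{theorem}

\begin{proof}
We first bound what a rival can add. An independent set of wrong views has at most one view per test and extends to a table. A fixed table agrees with wrong views of $t$ or more sampled tests with probability at most $\binom Mt M^{-t}\le1/t!$. Take $t=\Pi^2$ and a union bound over the at most $q^\Pi$ tables. With high probability, every independent set $S$ then has $|S\sm S^*|<\Pi^2$.

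We next bound what a rival evicts. By the Chernoff bound, every position is read by at least $M/(2\Pi)$ sampled tests, except with probability $\Pi e^{-M/(8\Pi)}=o(1)$. A wrong view differs from $H^*$ at some position, so it is adjacent to the true views of all tests that read this position. Hence $|S^*\sm S|\ge M/(2\Pi)$ whenever $S\not\subseteq S^*$.

Proper subsets of $S^*$ satisfy the inequality of Lemma~\ref{lem:exchange} trivially. So the graph is $\gamma$-stable for $\gamma=M/(2\Pi^3)\ge M^{1-\eps/2}\ge N^{1-\eps}$.
\end{proof}

\begin{remark}
Independent repetition of a PCP verifier does not give rigidity. Change one symbol of a correct proof. Typically only one repetition reads that symbol, and the others do nothing to detect the change. Property~3 must hold for such tables too.
\end{remark}

\section{Encoding a Unique Witness}\label{sec:encode}

This section replaces $a^*$ by a polynomial map $F^*$, and shows that local descriptions of anything else rarely agree with each other.

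\subsection{A rank gap}

We work with polynomials in $\xi_1,\dots,\xi_n$ modulo $\xi_i^2=\xi_i$, and write $\xi^T=\prod_{i\in T}\xi_i$. Each clause has a \emph{clause polynomial} $c$ of degree at most $3$, equal to $1$ on assignments that violate the clause and $0$ on the others. Consider $\F_Q$-linear functionals $L$ on polynomials of degree at most $2J$ such that
\[
L(1)=1,\qquad L(cp)=0\quad\text{for all clause polynomials $c$ and all $p$ with $\deg p\le2J-3$}.
\]
The \emph{moment matrix} of $L$ has entries $Z[T,T']=L(\xi^{T\cup T'})$ for $|T|,|T'|\le J$. Evaluation at $a^*$ is one such functional, which we call $L^*$. Its moment matrix is $Z^*=\mathbf v\mathbf v^{\top}$, where $\mathbf v$ is the $0/1$ vector of monomials evaluated at $a^*$.

\begin{lemma}\label{lem:rank}
If $L\ne L^*$, then its moment matrix has rank at least $2^h-1\ge2g$.
\end{lemma}

\begin{proof}
Let $L'=L-L^*$. It suffices to show that the bilinear form $(p,p')\mapsto L'(pp')$ on polynomials of degree at most $J$ has rank at least $2^h$. Let $T$ be a smallest set with $L'(\xi^T)\ne0$.

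Suppose first that $|T|\ge2h$. Take as rows the subsets of $T$ of size $\lfloor|T|/2\rfloor$, and as columns their complements in $T$. By minimality of $T$, this submatrix is diagonal with nonzero diagonal entries. Its order is at least $2^h$.

Now suppose that $|T|<2h$. Identify a subcube with its indicator $\chi$, a product of literals. For $\deg\chi\le h+1$, call $\chi$ \emph{live} if $L'(\chi p)\ne0$ for some $p$ of degree at most $2h$. Say that $\chi$ \emph{splits} if $\chi\xi_i$ and $\chi(1-\xi_i)$ are both live for some $i$.

We claim that a live $\chi$ of degree at most $h$ that does not split has $L'(\chi)\ne0$ and contains $a^*$. Indeed, for each $i$ there is $a_i\in\{0,1\}$ with $L'(\chi(\xi_i-a_i)p)=0$ whenever $\deg p\le2h$. Induction on the degree gives
\[
L'(\chi p)=p(a)L'(\chi)\qquad\text{whenever }\deg p\le2h+1.
\]
Since $\chi$ is live, $L'(\chi)\ne0$. Taking $p$ to be a clause polynomial shows that $a$ satisfies every clause, so $a=a^*$. Taking $p=\chi$ shows that $\chi(a)=1$. This proves the claim.

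The whole cube is live and $L'(1)=0$, so it splits. One of its two halves misses $a^*$. By the claim, we can split that half for $h$ further rounds. This gives $2^h$ pairwise disjoint live subcubes $\chi$ of degree at most $h+1$, each with a witness $p_\chi$. The matrix with entries $L'(\chi p_\chi\cdot\chi')$ is diagonal with nonzero diagonal entries, and $\deg(\chi p_\chi)\le3h+1=J$.
\end{proof}

\subsection{Checking the encoding at a few points}

There are at most $(n+1)^J\le m^r$ monomials of degree at most $J$. Pad with zeros, so that moment matrices have rows and columns indexed by $[m]^r$. Put $\rho=2r$ and regard $Z$ as a vector $z$ indexed by $[m]^\rho$. The conditions for being a padded moment matrix are linear equations with coefficients in $\F_2$. After deleting redundant equations and adding trivial ones, they read $Az=b$ with $A$ square. This system can be computed in polynomial time.

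For tuples $w,v,u\in(\F_Q^m)^\rho$, let $u^\otimes=u_1\otimes\dots\otimes u_\rho$, and write
\[
z[u]=\langle z,u^\otimes\rangle,\qquad b[w]=\langle b,w^\otimes\rangle,\qquad A[w;v]=\langle w^\otimes,Av^\otimes\rangle.
\]
Let $X$ be the vector space of triples $x=(w,v,u)$. Put $x^{(0)}=(0,0,u)$. For $j\in[\rho]$, let $x^{(j)}$ be $x$ with $u_j$ and $v_j$ set to zero.

We consider polynomial maps $F=(P,V_1,\dots,V_\rho,K_1,\dots,K_\rho)$ on $X$, where $P$ is a scalar, each $V_j$ is a vector of length $m$, and each $K_j$ is an $m\times m$ matrix. So $F$ takes values in $\F_Q^k$ with $k=O(m^2)$. We impose these equations:
\begin{gather}
P(x)=P(x^{(0)}),\quad V_j(x)=V_j(x^{(j)}),\quad K_j(x)=K_j(x^{(j)}),\quad P(x)=\langle V_j(x),u_j\rangle\quad(j\in[\rho]),\label{eq:lin}\\
\tr K_1(x)=b[w],\quad v_j^\top K_j(x)u_j=\tr K_{j+1}(x)\ \ (j<\rho),\quad v_\rho^\top K_\rho(x)u_\rho=A[w;v]P(x).\label{eq:sum}
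\end{gather}

\begin{lemma}\label{lem:unique}
For each solution $z$ of $Az=b$, exactly one polynomial map $F_z$ satisfies \eqref{eq:lin} and \eqref{eq:sum} identically and has $P=z[u]$. Its degree is at most $d$. No other polynomial map satisfies these identities.
\end{lemma}

\begin{proof}
For any $z$ and $0\le j\le\rho$, define the partial sum
\[
\Gamma_j=\sum_{i_{j+1},\dots,i_\rho\in[m]}A[w;v_1,\dots,v_j,e_{i_{j+1}},\dots,e_{i_\rho}]\;z[u_1,\dots,u_j,e_{i_{j+1}},\dots,e_{i_\rho}],
\]
where the $e_i$ are unit vectors. Then $\Gamma_\rho=A[w;v]z[u]$ and $\Gamma_0=\langle w^\otimes,Az\rangle$. For $j\ge1$, the sum $\Gamma_j$ is a bilinear form in $(v_j,u_j)$ whose matrix has trace $\Gamma_{j-1}$.

If $Az=b$, take $P=z[u]$, let $V_j$ be its coefficient vector in $u_j$, and let $K_j$ be the matrix of $\Gamma_j$. All the identities hold, and the degree is at most $3\rho=d$.

Conversely, \eqref{eq:lin} says that $P$ depends only on $u$ and is linear in each $u_j$. So $P=z[u]$ for some $z$, and the $V_j$ are determined. Since $K_j$ does not depend on $(v_j,u_j)$, downward induction on \eqref{eq:sum} shows that $K_j$ is the matrix of $\Gamma_j$. The first equation of \eqref{eq:sum} then gives $Az=b$.
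\end{proof}

Let $F^*$ be the map belonging to $Z^*$. A \emph{check} $\zeta$ consists of a point $x_0\in X$ and tuples $\alpha_{i\ell},\beta_{i\ell}\in(\F_q^m)^r$, for $i\in[g]$ and $\ell\in[2g]$. Its \emph{check points} are $x_0$, the points $x_0^{(j)}$ for $0\le j\le\rho$, and all points $(0,0,(\alpha_{i\ell},\beta_{j\ell'}))$. Their number $\kappa$ is a constant, and each depends $\F_q$-linearly on $\zeta$. Define the $g\times g$ matrix $E(F)$ by
\[
E_{ij}(F)=\sum_{\ell,\ell'\in[2g]}P\bigl(0,0,(\alpha_{i\ell},\beta_{j\ell'})\bigr).
\]
Call $F$ \emph{valid} for $\zeta$ if \eqref{eq:lin} and \eqref{eq:sum} hold at $x_0$ and $E(F)$ has rank at most one. Validity depends only on the values of $F$ at the check points.

Put $p_i=\sum_\ell\alpha_{i\ell}^\otimes$ and $p'_j=\sum_\ell\beta_{j\ell}^\otimes$. Then $E_{ij}(F_z)=p_i^\top Zp'_j$. In particular,
\begin{equation}\label{eq:true}
E_{ij}(F^*)=\langle p_i,\mathbf v\rangle\,\langle p'_j,\mathbf v\rangle,
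\end{equation}
with both factors in $\F_q$, and $F^*$ is always valid.

\begin{lemma}\label{lem:check}
A polynomial map $F\ne F^*$ of degree at most $d+1$ is valid for a uniform check with probability at most $q^{-f}$.
\end{lemma}

\begin{proof}
If one of the identities fails, then it holds at $x_0$ with probability at most $2d/Q\le q^{-f}$. Otherwise $F=F_z$, and $Z$ has rank at least $2g$ by Lemma~\ref{lem:rank}.

The vectors $p_i,p'_j$ are independent copies of one random vector $p$. We claim that, for every $\F_Q$-subspace $Y$ of codimension at least $c$, where $c\le g$,
\begin{equation}\label{eq:bias}
\Pr[p\in Y]\le2q^{-c}.
\end{equation}
Let $\psi$ be a nontrivial additive character of $\F_q$. For a nonzero $r$-linear form $\theta$ over $\F_q$, the average of $\psi(\theta(\alpha))$ is the probability that $\theta$ vanishes once all but its last argument are fixed. This is at most $r/q$. So every nontrivial Fourier coefficient of $p$ is at most $(r/q)^{2g}\le q^{-g}$. The vectors of $Y$ with entries in $\F_q$ form an $\F_q$-subspace of codimension at least $c$. Expanding its indicator in characters gives \eqref{eq:bias}.

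Reveal $Zp'_1,\dots,Zp'_g$ in order. By \eqref{eq:bias}, each lies in the span of its predecessors with probability at most $2q^{-g}$. So they span at least $g/2$ dimensions, except with probability at most $2^g(2q^{-g})^{g/2}$.

Given this, the map $p\mapsto(p^\top Zp'_j)_j$ has rank at least $g/2$. Reveal the rows of $E(F)$ in order. If $E(F)$ has rank at most one, then all rows but one lie in the span of their predecessors, and that span has dimension at most one. By \eqref{eq:bias}, this has probability at most $g(2q^{1-g/2})^{g-1}$. Since $g\ge8$, both bounds are $o(q^{-g^2/4})=o(q^{-f})$.
\end{proof}

\subsection{Local labels}

For a check $\zeta$ and points $x,x'\in X$, let $U$ be the $\F_Q$-span of $x$, $x'$ and the check points. The pair $B=(\zeta,U)$ is a \emph{block}. It does not record $x$ or $x'$. A \emph{label} of $B$ is a polynomial map $\lambda:U\to\F_Q^k$ of degree at most $d$. It is \emph{valid} if it is valid for $\zeta$, and \emph{wrong} if it differs from $F^*|_U$.

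Suppose each block is given a probability distribution over its labels. For $x\in X$ and $y\in\F_Q^k$, choose $\zeta$ and $x'$ uniformly, draw a label $\lambda$ of the resulting block, and define
\[
\nu_x(y)=\Pr[\lambda\text{ is valid and wrong, and }\lambda(x)=y].
\]

\begin{lemma}\label{lem:spread}
For all but a $q^{-f^2}$ fraction of $x\in X$, we have $\max_y\nu_x(y)\le2q^{-f}$.
\end{lemma}

\begin{proof}
Let $y(x)$ maximize $\nu_x$. Apply the low-degree test, with degree $d+1$, to the function $G(x,t)=\langle t,y(x)\rangle$ on $X\times\F_Q^k$. This space has dimension $O(m^2)=O(q)$, so $Q$ is large enough. From the resulting list, define polynomial maps $F_i(x)=(G_i(x,e_j))_{j\in[k]}$.

Let $\mathcal E$ be the event that $\lambda(x)=y(x)$ but $\lambda\ne F_i|_U$ for every $i$. We bound its probability for uniform $x$. Choose $t,t'\in\F_Q^k$ uniformly, and consider the line through $(x,t)$ in direction $(x',t')$. The direction is zero with probability at most $1/Q$.

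Fix $\zeta$ and a label for every block. Then $U$ depends only on the line, so restricting $\langle t,\lambda(x)\rangle$ assigns a polynomial of degree at most $d+1$ to each line. Hence, except with probability $Q^{-1/c_0}+1/Q$, the equality $\lambda(x)=y(x)$ implies that $\langle t,\lambda(x)\rangle=G_i(x,t)$ for some $i$.

If $\lambda\ne F_i|_U$, then $\langle t,\lambda(x)\rangle-G_i(x,t)$ is a nonzero polynomial on $U\times\F_Q^k$. Except with probability $1/Q$, the points $x,x'$ are linearly independent modulo the span $U_0$ of the check points. Given this and the block, $x$ is uniform on $U\sm U_0$, so the polynomial vanishes with probability at most $2(d+1)/Q$. Summing over the list,
\[
\Pr[\mathcal E]\le Q^{-1/c_0}+2/Q+2(d+1)Q^{-3/4}=O(Q^{-1/c_0}).
\]

Discard every $x$ with $\Pr[\mathcal E\mid x]>q^{-f}$, and every $x$ at which two distinct maps $F_i$ agree. By Markov's inequality and Schwartz--Zippel, the discarded fraction is at most
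\[
O(q^fQ^{-1/c_0})+(d+1)Q^{-1/2}\le q^{-f^2}.
\]
At a remaining $x$, at most one of the maps $F_i$ takes the value $y(x)$. Outside $\mathcal E$, a label counted by $\nu_x(y(x))$ is a restriction of this map, which must then differ from $F^*$ and be valid for $\zeta$. Since $\zeta$ is independent of $x$, Lemma~\ref{lem:check} gives $\nu_x(y(x))\le q^{-f}+q^{-f}$.
\end{proof}

\section{A Rigid Test System}\label{sec:tests}

From now on, linearity is over $\F_q$. The labels of a block $B$ form a vector space $\Lambda_B$. Our positions are the pairs $(B,\phi)$ with $\phi$ in the dual space $\Lambda_B^*$. The true table is $H^*(B,\phi)=\phi(F^*|_U)$.

\subsection{Queries}

A \emph{seed} has two parts.
\begin{itemize}
\item The \emph{shared part} is a point $x\in X$ and $f$ linear functionals $\ell_1,\dots,\ell_f:\F_Q^k\to\F_q$.
\item The \emph{private part} is a check $\zeta$, a point $x'\in X$, and two linear functionals $\omega_1,\omega_2$ on the space of polynomial maps $\F_Q^{\kappa+2}\to\F_Q^k$ of degree at most $d$.
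\end{itemize}
Each part ranges over a vector space. A seed determines a block $B=(\zeta,U)$, and a surjection $\Phi:\F_Q^{\kappa+2}\to U$ whose columns are the check points, $x$ and $x'$. Put $\phi_i(\lambda)=\omega_i(\lambda\circ\Phi)$. The map $\lambda\mapsto\lambda\circ\Phi$ is injective, so uniform $\omega_1,\omega_2$ give independent uniform $\phi_1,\phi_2\in\Lambda_B^*$.

Fix a basis of $\F_Q$ over $\F_q$. At $x_0$, each equation in \eqref{eq:lin} and \eqref{eq:sum} equates a linear function of the label with a known constant. The seed's \emph{query} reads the positions $(B,\phi)$ for all $\phi$ in the span $W$ of these generators:
\begin{enumerate}
\item[(a)] the $\F_q$-coordinates of those linear functions;
\item[(b)] the $\F_q$-coordinates of the entries $E_{ij}(\lambda)$;
\item[(c)] the functionals $\lambda\mapsto\ell_i(\lambda(x))$, for $i\in[f]$;
\item[(d)] $\phi_1$ and $\phi_2$.
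\end{enumerate}
Let $W_0$ be the span of (a)--(c). A table $H$ \emph{passes} the query if $H(B,\cdot)$ is linear on $W$, gives the known constants on (a), and gives a matrix of rank at most one on (b). It \emph{cheats} if it passes and differs from $H^*(B,\cdot)$ somewhere on $W$. Its \emph{answer} is its vector of values on (c).

\subsection{Cheating on many queries at once}

We decode a table into random labels by the usual Fourier method. Let $\psi$ be a nontrivial additive character of $\F_q$, and define
\[
\mu_B(\lambda)=\bigl|\E_{\phi\in\Lambda_B^*}\,\psi\bigl(H(B,\phi)-\phi(\lambda)\bigr)\bigr|^2 .
\]
By Parseval's identity, $\mu_B$ is a probability distribution on $\Lambda_B$. Say that $\lambda$ \emph{explains} $H$ on a subspace $W'$ if $\phi(\lambda)=H(B,\phi)$ for all $\phi\in W'$.

\begin{lemma}\label{lem:fourier}
If $H(B,\cdot)$ is linear on $W'$, then
\[
\Pr_{\phi}[H(B,\cdot)\text{ is linear on }W'+\langle\phi\rangle]\le\Pr_{\lambda\sim\mu_B}[\lambda\text{ explains $H$ on }W'].
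\]
\end{lemma}

\begin{proof}
Let $\Psi(\phi)=\E_{\phi'\in W'}\,\psi(H(B,\phi+\phi')-H(B,\phi'))$. This averaging keeps the Fourier coefficients of $\psi(H(B,\cdot))$ at labels that explain $H$ on $W'$, and kills the others. So the right side equals $\E_\phi|\Psi(\phi)|^2$. Whenever the event on the left occurs, $|\Psi(\phi)|=1$.
\end{proof}

The next lemma is the source of our savings. Its exponent is quadratic in $f$, while the true responses to $f$ queries are described by only $O(fg)$ symbols.

\begin{lemma}\label{lem:group}
Fix a table $H$. Choose a shared part and $f$ private parts uniformly and independently. The probability that $H$ cheats on all $f$ resulting queries, with the same answer on each, is at most $3\cdot4^fq^{-f^2/4}$.
\end{lemma}

\begin{proof}
Define $\nu_x$ from the distributions $\mu_B$. Fix the shared part and a vector $a\in\F_q^f$, and write $\ell=(\ell_1,\dots,\ell_f)$.

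Suppose $H$ cheats on a query with answer $a$. By linearity, it differs from $H^*$ on $W'=W_0+\langle\phi_i\rangle$ for some $i\in\{1,2\}$. Any label that explains $H$ on $W'$ is valid and wrong, and has $\ell(\lambda(x))=a$. Apply Lemma~\ref{lem:fourier} with $\phi=\phi_{3-i}$, and sum over $i$. We find that one query is cheated on with answer $a$ with probability at most $2\nu_x(\ell^{-1}(a))$.

The private parts are independent, and $\nu_x$ does not depend on $\ell$. So the probability in the lemma is at most
\[
2^f\,\E_{x,\ell}\sum_a\nu_x(\ell^{-1}(a))^f
=2^f\,\E_x\sum_{y_1,\dots,y_f}q^{-f\dim(y_1,\dots,y_f)}\prod_{j}\nu_x(y_j),
\]
where $\dim$ is the dimension of the affine span over $\F_q$. The inner sum is at most $1$, so the exceptional points of Lemma~\ref{lem:spread} contribute at most $q^{-f^2}$ to the expectation.

Fix any other $x$, and let $t=f/2$. Tuples of dimension at least $t$ contribute at most $q^{-ft}$. In a tuple of smaller dimension, at least $t$ entries lie in the affine span of their predecessors. Such a span has at most $q^{t-1}$ points, so its $\nu_x$-measure is at most $2q^{t-1-f}\le q^{-t}$. There are at most $2^f$ choices of $t$ indices, so these tuples contribute at most $2^fq^{-t^2}$. Adding the three contributions proves the lemma.
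\end{proof}

\subsection{Tying the queries together}

A \emph{test} consists of $q^2$ queries, indexed by $(\sigma,\tau)\in\F_q^2$. The shared part is a uniformly random polynomial in $\sigma$ of degree less than $D$. The private part is an independent, uniformly random polynomial of degree less than $D$ in $\sigma$ and less than $f$ in $\tau$. The coefficients lie in the respective vector spaces.

Say that a polynomial in $\F_q[\sigma,\tau]$ has \emph{order $e$} if its degree is less than $eD$ in $\sigma$ and less than $ef$ in $\tau$. A \emph{view} of the test is specified by:
\begin{itemize}
\item polynomials $R_1,\dots,R_g,R'_1,\dots,R'_g$ of order $r$;
\item polynomials $Y_1,\dots,Y_f$ in $\sigma$ alone, of order $d+1$;
\item polynomials $O_1,O_2$ of order $d+1$.
\end{itemize}
At query $(\sigma,\tau)$, the view assigns the known constants to (a), the coordinates of $R_iR'_j$ to (b), the values $Y_i$ to (c), and the values $O_i$ to (d). It is then extended linearly to $W$. We discard the specification if a linear extension does not exist, or if two queries give one position different values.

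Let $\Pi$ be the number of seeds, and put $M=q^{Df^2/8}$.

\begin{theorem}\label{thm:rigid}
This test system is $(M,\Pi)$-rigid at $H^*$.
\end{theorem}

\begin{proof}
Every position $(B,\phi)$ arises from some seed with block $B$ and $\phi_1=\phi$. The seed of query $(0,0)$ is uniform. This gives Property~1.

For Property~2, the two factors in \eqref{eq:true} have degree at most $r$ in the coordinates of the seed. The true values on (c) and (d) have degree at most $d+1$ in those coordinates, and the values on (c) depend only on the shared part. Hence $H^*$ restricts to a view. The number of views is at most $q^{(2g+3)(d+1)^2Df}$. Its logarithm to base $M$ is
\[
\frac{8(2g+3)(d+1)^2}{f}\le\frac{96(d+1)^2}{g}\le\frac\eps4,
\]
by \eqref{eq:gap}.

For Property~3, suppose that $H$ agrees with a wrong view. Then $H$ passes every query, and its answer depends only on $\sigma$. Moreover, one of the polynomials $R_iR'_j$, $Y_i$, $O_i$ differs from its true counterpart. The difference is a nonzero polynomial of order $d+1$, and $H$ cheats wherever it does not vanish. Since $q\ge4(d+1)D$ and $D\ge f$, there are at least $3q/4$ values of $\sigma$, each having at least $3q/4$ values of $\tau$, at which $H$ cheats.

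Independently of the test, choose $D$ distinct random values of $\sigma$, and for each of them choose $f$ distinct random values of $\tau$. Each successive choice is among the values just described with probability at least $1/2$. So, with probability at least $2^{-D(f+1)}$, the table cheats on all $Df$ chosen queries, with a common answer for each $\sigma$.

On the other hand, fix these choices. By interpolation, a random test gives $D$ independent groups of queries, each distributed as in Lemma~\ref{lem:group}. Therefore
\[
\Pr[H\text{ agrees with a wrong view}]\le2^{D(f+1)}\bigl(3\cdot4^fq^{-f^2/4}\bigr)^D\le q^{-Df^2/8}=1/M.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

A seed consists of at most $C'm^2$ elements of $\F_q$, where $C'$ does not depend on $C$. Choose $C$ so that $C'\le\eps Cf^2/64$. Then $q\le\Pi\le M^{\eps/8}$, and
\[
\log M=O(m^2\log m)=O(n^{2\delta/3}\log n)=O(n^\delta).
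\]

The tests and their views are defined from the system $Az=b$ without reference to $a^*$. So we can sample the conflict graph in time $M^{O(1)}$. By Theorems~\ref{thm:graph} and~\ref{thm:rigid}, with high probability it is $N^{1-\eps}$-stable and its optimum reveals $H^*$ at every position.

Run the assumed algorithm on this graph, stopping it at its time bound. Every point of $X$ lies in some block, so $H^*$ gives every value of $F^*$. In particular it gives the entries $Z^*[\{i\},\emptyset]=a_i^*$. We have found $a^*$ in time $2^{n^{O(\delta)}}$, where the constant in the exponent depends only on the assumed algorithm.

Finally, apply this procedure to polynomially many outputs of the reduction of~\cite{VV}, and accept only if a satisfying assignment is found and verified. That reduction increases the size polynomially. Since $\delta$ was arbitrary, the theorem follows. \qed

\appendix
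\section{Consequences for Other Problems}\label{app}

Stability is defined in the same way for minimization problems: the optimum must remain the unique optimum when each cost is multiplied by a factor from $[1,\gamma]$.

\begin{corollary}
Suppose that, for some $\delta>0$, 3SAT has no randomized algorithm running in time $2^{O(n^\delta)}$. Then for every $\eps\in(0,1)$ there is no polynomial-time algorithm for:
\begin{enumerate}
\item $N^{1-\eps}$-stable Vertex Cover on $N$ vertices, or Set Cover with $N$ sets;
\item $N^{1-\eps}$-stable Multicut on a star with $N$ edges;
\item $k^{1-\eps}$-stable Node Multiway Cut with $k$ terminals;
\item $p^{1-\eps}$-stable maximization of an additive function over the intersection of $p$ partition matroids, and hence over $p$-extendible systems.
\end{enumerate}
Here $k$ and $p$ are part of the input.
\end{corollary}

\begin{proof}
Under any weights, the minimum vertex covers are the complements of the maximum independent sets. So the two problems have the same stable instances. Vertex Cover is the case of Set Cover in which the sets are vertices and the elements are edges.

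For Multicut, give the star one leaf per vertex and one terminal pair per edge. For Node Multiway Cut, attach a new undeletable terminal to each vertex, so that $k=N$. In both cases the feasible solutions are exactly the vertex covers, with the same weights.

For the last item, partition the edges into $p=N$ possibly empty matchings. Each matching defines a partition matroid on the vertices that allows at most one endpoint of each of its edges. The common independent sets of these matroids are the independent sets of the graph.

In each case, Theorem~\ref{thm:main} applies.
\end{proof}

The last two bounds are nearly tight. There are polynomial-time algorithms for $(k-1)$-stable Node Multiway Cut~\cite{ABBCD} and for $p$-stable $p$-extendible systems~\cite{CRV}.

\end{document}
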